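# Global Partially Regular Solutions of the Homogeneous $p$-Harmonic Map Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the homogeneous $p$-harmonic map flow from $\mathbb R^d$, or from a flat torus, into an arbitrary closed manifold. For every $1<p<\infty$ and every initial datum of uniformly locally finite energy, we construct a global solution whose gradient is Hölder continuous outside a closed set of parabolic codimension at least $p$. Both the regularized and the unregularized flow are covered. The main ingredient is a Hölder estimate for the gradient of solutions of the normalized parabolic $p$-Laplace system. This solves an existence problem left open by Hupp and Miśkiewicz.

## 1. Introduction

The heat flow of harmonic maps was introduced by Eells & Sampson [7] in order to deform a given map into a critical point of the Dirichlet energy. For general targets the flow develops singularities. Chen & Struwe [5] constructed global weak solutions that are smooth outside a closed set of parabolic codimension two. Their proof combines a Ginzburg-Landau penalization with the monotonicity formula of Struwe [17].

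Energies with growth $p\ne2$ arise both in geometry and in materials science. For instance, Ball & Bedford [1] proposed a subquadratic energy for nematic liquid crystals, under which line defects have finite energy. The $L^2$-gradient flow of the $p$-energy has been studied by Chen, Hong & Hungerbühler [4], Hungerbühler [10] and Misawa [15], among others. That flow has neither the scaling of the heat equation nor an exact analogue of Struwe's formula.

Hupp & Miśkiewicz [11] observed that both properties are restored if the velocity is measured with the weight $|\nabla u|^{p-2}$. They called the result the *homogeneous $p$-harmonic map flow*. For $p\ge2$ and a regularized energy, they carried out the Chen-Struwe programme under the hypothesis that the penalized flow has global smooth solutions. They left this hypothesis open, even for a Euclidean target, and they did not remove the regularization.

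What is missing is a Hölder estimate for the gradient, for a coupled system which is not in divergence form. In the scalar case this estimate is due to Jin & Silvestre [12], whose proof uses tools specific to scalar equations. For maps from surfaces, Hong & Yin [9] treated the regularized flow when $p$ is slightly larger than $2$.

We prove the missing estimate in all dimensions and for all $1<p<\infty$, uniformly in the regularization. We deduce an unconditional Chen-Struwe theorem, which includes the subquadratic range and the unregularized flow.

Our starting point is the work of Canevari, Majumdar & Stroffolini [3] on Landau-de Gennes minimizers with a subquadratic elastic energy. Following Uhlenbeck [20], they show that the elastic energy density is a subsolution of a scalar equation in divergence form. The ellipticity of this equation is unaffected by rescaling, even though the energy is not homogeneous. Together with a monotonicity formula, this yields estimates that are uniform in the penalization. We show that a sufficiently high power of the energy density has the same property along the homogeneous flow. For scalar equations, devices of this kind go back to Ladyzhenskaya & Ural'tseva; see [13].

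We then use the alternative between a degenerate and a non-degenerate regime, as in [20] and in DiBenedetto & Friedman [6]. The main new difficulty is that, for $p>2$, the dissipation does not control $\partial_tu$ where $\nabla u$ is small. We deal with this by multiplying $\partial_tu$ by the energy density, which satisfies a balance law. This gives both continuity in time and a Caccioppoli inequality. The penalization and the monotonicity formula of Section 4 are taken from [11], which also contains an $\varepsilon$-regularity theorem for $p\geq2$. We include proofs valid for all $p>1$.

## 2. Setting of the problem and main results

Let $1<p<\infty$, $q:=(p-2)/2$ and $\delta\ge0$. Let $N\subset\mathbb R^m$ be a smooth closed submanifold, with second fundamental form $\mathrm{II}$. For a map $u=u(x,t)$ with $x\in\mathbb R^d$, we regard $\nabla u$ as an $m\times d$ matrix and set
$$w:=\delta^2+|\nabla u|^2,\qquad a:=w^q,\qquad \rho:=w^{p/2}.$$
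The homogeneous flow of the energy $\frac1p\int\rho$ is
$$a\,\partial_tu=\operatorname{div}(a\nabla u)-a\,\mathrm{II}_u(\nabla u,\nabla u),\tag{1}$$
where $\mathrm{II}_u(\nabla u,\nabla u)=\sum_i\mathrm{II}_u(\partial_iu,\partial_iu)$ is the normal part of $\Delta u$. Where $w>0$, it is equivalent to
$$\partial_tu=\Delta u+q\,\frac{(\nabla u)\nabla w}{w}-\mathrm{II}_u(\nabla u,\nabla u).\tag{2}$$
For $p<2$ and $\delta>0$, the energy is, up to constants, the model example of [3]. For $\delta=0$, the expressions $a\partial_tu$, $a|\partial_tu|^2$ and $(\nabla u)\nabla w/w$ are defined to be zero on $\{w=0\}$.

**Theorem 1.** *Let $1<p<\infty$ and $\delta\ge0$. Let $u_0\in W^{1,p}_{\rm loc}(\mathbb R^d;N)$ satisfy $\sup_x\int_{B_1(x)}|\nabla u_0|^p<\infty$. Then there exist $u\in C([0,\infty);L^1_{\rm loc}(\mathbb R^d;N))$, with $u(0)=u_0$, and a relatively closed set $\Sigma\subset\mathbb R^d\times(0,\infty)$ with the following properties.*

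*(i) Outside $\Sigma$, the maps $u$ and $\nabla u$ are locally Hölder continuous. On $\{w>0\}\setminus\Sigma$, the map $u$ is smooth and solves (2).*

*(ii) If $p>d$, then $\Sigma$ is empty. If $p\le d$, then $\Sigma$ has locally finite parabolic Hausdorff measure $\mathcal H_{\rm par}^{d+2-p}$, and every time slice $\Sigma_t$ has locally finite $\mathcal H^{d-p}$ measure. If in addition $p$ is not an integer, then $\mathcal H^{d+2-p}_{\rm par}(\Sigma)=0$.*

*(iii) For every $T>0$,*
$$\sup_x\Big(\sup_{t\le T}\int_{B_1(x)}\rho(t)+\int_0^T\!\!\int_{B_1(x)}a|\partial_tu|^2\Big)<\infty.\tag{3}$$
*If $u_0$ is periodic, then so is $u$, and for every $t>0$*
$$\int_{\mathbb T^d}\rho(t)+p\int_0^t\!\!\int_{\mathbb T^d}a|\partial_tu|^2\le\int_{\mathbb T^d}\rho(0).$$

*(iv) If $\delta>0$ or $p\ge2$, then $a\partial_tu\in L^1_{\rm loc}$ and (1) holds in the sense of distributions on $\mathbb R^d\times(0,\infty)$.*

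*(v) If $\delta=0$ and $p<2$, then $\partial_tu\in L^p_{\rm loc}(\mathbb R^d\times[0,\infty))$, $\nabla^2u\in L^2_{\rm loc}$ outside $\Sigma$, and (2) holds almost everywhere.*

In case (v) the weight $a$ is infinite at critical points, which is why we use the form (2). We make no claim about uniqueness.

Theorem 1 rests on the following estimate. For $z=(x,t)$, we write $Q_r(z):=B_r(x)\times(t-r^2,t)$ and $Q_r:=Q_r(0)$. The parabolic distance is $\mathsf d(z,z'):=\max\{|x-x'|,|t-t'|^{1/2}\}$.

**Theorem 2.** *There exist $\alpha\in(0,1)$ and $C$, depending only on $d,m,p$, with the following property. Let $\delta>0$, and let $u\colon Q_2\to\mathbb R^m$ satisfy $\partial_tu,\nabla^2u\in L^2(Q_2)$, $w\le\lambda^2$ and*
$$\big|\partial_tu-a^{-1}\operatorname{div}(a\nabla u)\big|\le\sqrt w\qquad\text{a.e. in }Q_2.$$
*Then, for all $z,z'\in Q_1$,*
$$|u(z)-u(z')|\le C\lambda\,\mathsf d(z,z'),\qquad|\nabla u(z)-\nabla u(z')|\le C\lambda\,\mathsf d(z,z')^\alpha.\tag{4}$$

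### 2.1 Notation, linear theory

We write $X\lesssim Y$ for $X\le CY$. In Section 3 the constants depend only on $d,m,p$. In Section 4 they may also depend on $N$. Affine maps are always independent of time.

We use four classical facts. In each of them, the ellipticity constants are $\min\{1,p-1\}$ and $\max\{1,p-1\}$. The first two concern scalar equations with a measurable elliptic matrix $\mathcal A$; see [19].

**(L1)** If $U\ge0$ and $\partial_tU-\operatorname{div}(\mathcal A\nabla U+bU)\le cU$ weakly in $Q_r$, with $r|b|+r^2|c|\lesssim1$, then $\sup_{Q_{r/2}}U\lesssim r^{-d-2}\int_{Q_r}U$.

**(L2)** If $U\ge0$ and $\partial_tU-\operatorname{div}(\mathcal A\nabla U+g_1)\ge g_0$ weakly in $Q_2$, then for $0<\sigma<1$
$$\int_{B_1\times(-1,-\sigma)}U\le C_\sigma\Big(\operatorname*{ess\,inf}_{B_1\times(-\sigma/2,0)}U+\|g_0\|_\infty+\|g_1\|_\infty\Big).$$

The other two follow from the $L^r$ and Schauder theories for systems satisfying the Legendre condition; see [13, Ch. VII] and [18, Ch. 15].

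**(L3)** If $\partial_tv-\operatorname{div}(\mathbb A\nabla v)=g$ in $Q_{1/2}$ with $\mathbb A$ constant, then there is an affine map $\ell$ such that
$$|\nabla\ell|+\sup_{r\le1/4}r^{-7/4}\|v-\ell\|_{L^\infty(Q_r)}\lesssim\|v\|_{L^2}+\|g\|_{L^\infty}.$$

**(L4)** Consider a system $\partial_tu=\mathbb A(u,\nabla u)\nabla^2u+b(u,\nabla u)$ with smooth coefficients. A solution with $\partial_tu,\nabla^2u\in L^2_{\rm loc}$ and with $u,\nabla u$ Hölder continuous is smooth, with interior estimates. For a datum in $C_b^\infty(\mathbb R^d)$, the Cauchy problem has a unique local solution in $C^\infty_b$. It can be continued as long as the Hölder norms of $u$ and $\nabla u$ remain bounded.

## 3. Regularity for the normalized system

We work in a class that also contains the solutions of the penalized flow.

**Definition 1.** Let $0\le\Lambda\le1$. A map $u\colon Q_2\to\mathbb R^m$ with $\partial_tu,\nabla^2u\in L^2(Q_2)$ is *$\Lambda$-admissible* if there is a smooth function $h\colon\mathbb R^m\to\mathbb R$, with $\inf h>0$ and $\sup|Dh|\le\Lambda(\inf h)^p$, such that
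$$w:=|\nabla u|^2+h(u)\le1,\qquad\partial_tu=\Delta u+q\frac{(\nabla u)\nabla w}{w}+f,\qquad|f|\le\Lambda\sqrt w.\tag{5}$$

From now on, $a$ and $\rho$ are defined in terms of this $w$. This section is devoted to the following result.

**Proposition 1.** *Every $1$-admissible map satisfies (4) with $\lambda=1$.*

Theorem 2 follows by applying Proposition 1 to $u/\lambda$, with $h=\delta^2/\lambda^2$.

### 3.1 Preliminaries

The class is stable under scaling. Suppose that $r,\lambda\le1$ and that $w\le\lambda^2$ in $Q_{2r}(z_0)\subset Q_2$. Then
$$\tilde u(x,t):=(\lambda r)^{-1}u(x_0+rx,t_0+r^2t)\tag{6}$$
is $r\Lambda$-admissible, with $\tilde h(y)=\lambda^{-2}h(\lambda ry)$. When $z_0=0$ and $\lambda=1$, we denote this map by $u_r$.

Admissible maps are Lipschitz in $x$ and continuous in time with values in $L^2$, so they are continuous. We set
$$A:=a\nabla u,\qquad\mathcal D:=a\big(|\partial_tu|^2+|\nabla^2u|^2\big).$$
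The following bounds are immediate from Definition 1:
$$\begin{gathered}|Dh|\le\Lambda\min\{\sqrt w,\sqrt a\},\qquad\rho\le\sqrt a,\qquad|\nabla\rho|+|\nabla(\rho\nabla u)|\lesssim\sqrt{\mathcal D}+\Lambda,\\ |\partial_tu|+w^{-1/2}|\nabla w|+a^{-1}|\nabla A|\lesssim|\nabla^2u|+\Lambda\sqrt w.\end{gathered}\tag{7}$$

Since $w$ is bounded above and away from zero, the chain and product rules used below are justified by mollification. From $\operatorname{div}A=a(\partial_tu-f)$ we obtain the balance law
$$\partial_t\rho=\operatorname{div}J+G,\qquad J:=pA^T\partial_tu,\qquad G:=-pa|\partial_tu|^2+pa\big(f+\tfrac12Dh\big)\cdot\partial_tu.\tag{8}$$
Here $|J|\lesssim\sqrt{\mathcal D}$ and $|G|\lesssim\mathcal D+\Lambda^2$. If $\ell$ is affine and $v=u-\ell$, then
$$\partial_t(\rho v)=\rho\,\partial_tu+\operatorname{div}(v\otimes J)-(\nabla v)J+vG.\tag{9}$$

**Lemma 1.** *Let $u$ be $\Lambda$-admissible, let $0\le\chi\in C^1_c(B_2)$, and let $\xi,A_0$ be constant matrices. Then, for a.e. $t$,*
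$$\frac{d}{dt}\int\chi^2\rho+\frac p2\int\chi^2a|\partial_tu|^2\lesssim\int\big(|\nabla\chi|^2+\Lambda^2\chi^2\big)\rho,\tag{10}$$
$$\int\chi^2a|\nabla^2u|^2\lesssim\int\chi^2\big(a|\partial_tu|^2+\Lambda^2\big)+\min\{I_1,I_2\},\tag{11}$$
*where*
$$I_1:=\int\chi|\nabla\chi||A-A_0||\nabla^2u|,\qquad I_2:=\int\chi|\nabla\chi||\nabla u-\xi||\nabla A|.$$
*In particular, $\int_{Q_{3/2}}\mathcal D\lesssim1$.*

*Proof.* Estimate (10) follows from (8) and Young's inequality, since $aw=\rho$. Next, we have
$$\sum_k\partial_kA:\partial_k\nabla u\ge\min\{1,p-1\}\,a|\nabla^2u|^2-C\Lambda a\sqrt w\,|\nabla^2u|,$$
$$|\operatorname{div}A\cdot\Delta u|\lesssim a\big(|\partial_tu|+\Lambda\sqrt w\big)|\nabla^2u|.$$
It therefore suffices to bound
$$\int\chi^2\Big(\sum_k\partial_kA:\partial_k\nabla u-\operatorname{div}A\cdot\Delta u\Big).$$
We integrate by parts, removing the derivatives either from $A-A_0$ or from $\nabla u-\xi$. In both cases the terms without $\nabla\chi$ cancel. The remaining terms are bounded by $CI_1$ and $CI_2$ respectively. This proves (11). The last assertion follows from (10), (11) with $A_0=0$, and Young's inequality. ∎

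### 3.2 A scalar subsolution

Define
$$\mathcal A:=\mathrm{Id}+(p-2)\,w^{-1}(\nabla u)^T\nabla u.$$
Its eigenvalues lie between $\min\{1,p-1\}$ and $\max\{1,p-1\}$, whatever $h$ is.

**Lemma 2.** *For every sufficiently large $s$, depending only on $d,m,p$, each $\Lambda$-admissible map satisfies*
$$\partial_tw^s-\operatorname{div}\big(\mathcal A\nabla w^s+b\,w^s\big)+w^{s-1}|\nabla^2u|^2\le C_s\Lambda^2w^s\tag{12}$$
*weakly, for some vector field $b$ with $|b|\le C_s\Lambda$.*

*Proof.* Let $g:=\partial_tu-\Delta u\in L^2$. In the sense of distributions,
$$(\partial_t-\Delta)|\nabla u|^2=2\operatorname{div}\big((\nabla u)^Tg\big)-2\Delta u\cdot g-2|\nabla^2u|^2.$$
We insert (5) in the divergence term and add $\partial_th(u)$. With $B:=(\nabla u)^T(2f-Dh)$, this gives
$$\partial_tw-\operatorname{div}(\mathcal A\nabla w+B)=-2|\nabla^2u|^2-2\Delta u\cdot g+Dh\cdot\partial_tu.\tag{13}$$
We have $|B|\lesssim\Lambda w$ and $|g|\lesssim|\nabla w|/\sqrt w+\Lambda\sqrt w$. Hence the right-hand side of (13) is at most
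$$-|\nabla^2u|^2+C|\nabla w|^2/w+C\Lambda^2w,$$
with $C$ independent of $s$. Multiply (13) by $sw^{s-1}$ and move this factor inside the divergence. This produces, on the right-hand side, the term
$$-s(s-1)w^{s-2}(\mathcal A\nabla w+B)\cdot\nabla w\le s(s-1)w^{s-1}\big(-c|\nabla w|^2/w+C\Lambda^2w\big).$$
For large $s$, it absorbs the other term containing $|\nabla w|^2/w$. This proves (12), with $b=sB/w$. ∎

We fix $s\ge\max\{4,p\}$, large enough for Lemma 2 and for Lemma 7 below.

### 3.3 Continuity in time

**Lemma 3.** *Every $1$-admissible map satisfies $|u(z)-u(z')|\lesssim\mathsf d(z,z')$ in $Q_1$.*

*Proof.* By (6), it suffices to bound the oscillation of $u(0,\cdot)$ on $(-1,0)$. Given $h_*>0$, let $C_*$ be the supremum of this oscillation over all $1$-admissible maps with $\inf h\ge h_*$. This class is preserved by (6). We show first that $C_*$ is finite, and then that it is bounded independently of $h_*$.

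Let $k:=3d+4s$. Take $\chi\in C_c^\infty(B_{3/2};[0,1])$ with $\chi=1$ on $B_1$, and set
$$E(t):=\int\chi^k\rho,\qquad\bar u(t):=E(t)^{-1}\int\chi^k\rho\,u.$$

*Intervals where $E$ is bounded below.* We have $|u-\bar u|\le3$ on $B_{3/2}$. By (8),
$$E\,|\bar u'|=\Big|\int\chi^k\rho\,\partial_tu+\big\langle\partial_t\rho,\chi^k(u-\bar u)\big\rangle\Big|\lesssim1+\int_{B_{3/2}}\mathcal D(t).$$
By Lemma 1, the oscillation of $u(0,\cdot)$ on any subinterval of $(-1,0)$ where $E\ge E_0$ is at most $C(1+E_0^{-1})$. Since $E\gtrsim h_*^{p/2}$, we have $C_*<\infty$.

*Intervals where $E$ is small.* By (10) and Hölder's inequality,
$$E'\lesssim\int\chi^{k-2}\rho\lesssim E^{1-2/k}.$$
Let $0<\tau<1$, and suppose that $E(t_1)\le\tau^{k/2}$ for some $t_1\in[-1,0)$. Then $E\lesssim\tau^{k/2}$ on $I:=[t_1,\min\{t_1+\tau,0\})$.

Take $t=t_1+\sigma\in I$ with $\sigma>0$, and let $r:=\sqrt\sigma/4$. By Lemma 2, (L1) and the inequality $w^s\le\rho$,
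$$\sup_{Q_{2r}(0,t)}w^s\lesssim r^{-d}\tau^{k/2}.$$
Thus $\lambda:=\sup_{Q_{2r}(0,t)}\sqrt w$ satisfies $\lambda\lesssim\tau$ if $\sigma\ge\tau^3$, and $\lambda\le1$ in any case. By (6), the oscillation of $u(0,\cdot)$ on $(t-r^2,t)$ is at most $C_*\lambda r$. Summing over a geometric sequence of values of $\sigma$, with ratio $15/16$, we find that the oscillation on $I$ is at most $CC_*\tau^{3/2}$.

*Conclusion.* Partition $(-1,0)$ from left to right, as follows. If $E\le\tau^{k/2}$ at the current time, advance by $\tau$. Otherwise, advance until $E$ reaches $\tau^{k/2}$. Stop at time $0$. There are at most $\tau^{-1}+2$ intervals of each kind, so
$$C_*\le CC_*\tau^{1/2}+C(\tau).$$
Choosing $\tau$ small completes the proof. ∎

### 3.4 An excess decay estimate

By Lemma 3, $u(0)$ is well defined. For an affine map $\ell$, we write
$$v:=u-\ell,\qquad\xi:=\nabla\ell,\qquad h_0:=h(u(0)),\qquad w_0:=|\xi|^2+h_0,$$
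$$\|v\|_*^2:=\sup_{-1<t<0}\int_{B_1}|v|^2,\qquad Y(u,\ell):=\|v\|_*^2+\int_{Q_1}\mathcal D+\Lambda^2.$$
In $Y(u_r,\ell_r)$, the parameter $\Lambda$ is replaced by $r\Lambda$.

**Lemma 4.** *There exist $\theta\in(0,1/8)$ and $\eta_0,C_1>0$ with the following property. If $u$ is $\Lambda$-admissible, $1/2\le w_0\le2$ and $Y(u,\ell)\le\eta_0$, then there is an affine map $\ell'$ such that*
$$|\nabla\ell'-\nabla\ell|^2\le C_1Y(u,\ell),\qquad Y(u_\theta,\ell'_\theta)\le\theta\,Y(u,\ell).$$

The proof requires a Caccioppoli inequality.

**Lemma 5.** *If $u$ is $\Lambda$-admissible and $1/4\le w_0\le4$, then*
$$\sup_{-1/4<t<0}\int_{B_{1/2}}|\nabla v|^2+\int_{Q_{1/2}}\mathcal D\;\lesssim\;\Xi:=\|v\|_*^2+\Lambda^2+\|v\|_{L^\infty(Q_1)}\int_{Q_1}\mathcal D.$$

*Proof.* The left-hand side is bounded, by Lemma 1. We may therefore assume that $\Lambda$ is small and $\|v\|_*\le1$, so that $|v|\lesssim1$. By Lemma 3, $|h(u)-h_0|\lesssim\Lambda$ on $Q_1$. Set
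$$a_0:=w_0^q,\qquad\rho_0:=w_0^{p/2},\qquad A_0:=a_0\xi,\qquad\gamma:=|\nabla v|+\Lambda,$$
$$\mathcal E:=\rho-\rho_0-pA_0:\nabla v-\tfrac p2a_0\big(h(u)-h_0\big).$$

*Step 1: pointwise bounds.* On $Q_1$ we have
$$|\rho-\rho_0|+|A-A_0|+|\rho\nabla u-\rho_0\xi|\lesssim\gamma,\qquad\Big|A-\frac\rho{\rho_0}A_0\Big|\lesssim\sqrt a\,\gamma,\qquad|\mathcal E|\lesssim\gamma^2.\tag{14}$$
Where $|\nabla v|$ is small, we have $w\ge1/8$, and (14) follows from Taylor's formula. Elsewhere, it follows from the boundedness of the left-hand sides and from $|A|+\rho\lesssim\sqrt a$. We also have
$$\mathcal E\ge c|\nabla v|^2-C\Lambda^2,\qquad(\rho\nabla u-\rho_0\xi):\nabla v\ge c|\nabla v|^2-C\Lambda^2.\tag{15}$$
To see this, recall that for $r>1$ and $\eta>0$ the function $\zeta\mapsto(|\zeta|^2+\eta)^{r/2}$ exceeds its linearization at $\xi$ by at least
$$c\,(\eta+|\xi|^2+|\zeta|^2)^{(r-2)/2}|\zeta-\xi|^2.$$
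Apply this with $\eta=h(u)$ and with $r=p$, $r=p+2$. Then expand in $\eta$, around $h_0$, the terms evaluated at $\xi$. These terms are smooth, since $|\xi|^2+h(u)\ge1/8$.

Let $\chi$ be a smooth cut-off, equal to $1$ on $Q_{1/2}$ and vanishing near the parabolic boundary of $Q_1$. Put
$$X:=\int_{Q_1}\chi^4\mathcal D,\qquad W:=\int_{Q_1}\chi^2\gamma^2.$$

*Step 2: the gradient.* Multiply the second inequality in (15) by $\chi^2$ and integrate by parts in $x$. By (7) and (14),
$$W\lesssim\Lambda^2+\int_{Q_1}|v|\big(\chi^2\sqrt{\mathcal D}+\chi\gamma\big).$$
Hence
$$W\lesssim\|v\|_*\sqrt X+\Xi.\tag{16}$$

*Step 3: the time derivative.* By (7) and (8),
$$\partial_t\mathcal E=p\operatorname{div}\big((A-A_0)^T\partial_tu\big)-pa|\partial_tu|^2+O\big(\Lambda\sqrt{\mathcal D}\big).$$
Multiply by $\chi^4$ and integrate up to a time $t_1<0$. In the flux, we write
$$A-A_0=\Big(A-\frac\rho{\rho_0}A_0\Big)+\frac{\rho-\rho_0}{\rho_0}A_0.$$
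With $\psi:=\rho_0^{-1}A_0\nabla\chi^4$, the bounds (14) give
$$\int\chi^4\mathcal E(t_1)+p\iint_{t<t_1}\chi^4a|\partial_tu|^2\lesssim W+\sqrt{WX}+\Big|\iint_{t<t_1}(\rho-\rho_0)\,\psi\cdot\partial_tv\Big|.$$
The last integral contains $\partial_tv$ without the weight $\sqrt a$. However, by (9),
$$(\rho-\rho_0)\partial_tv=\partial_t\big((\rho-\rho_0)v\big)-\operatorname{div}(v\otimes J)+(\nabla v)J-vG.$$
Since $|\psi|\lesssim\chi^3$ and $|\nabla\psi|+|\partial_t\psi|\lesssim\chi^2$, that integral is bounded by a constant times
$$\int(\chi^3\gamma|v|)(t_1)+\int_{Q_1}\Big(\chi^2\gamma|v|+\chi^2|v|\sqrt{\mathcal D}+\chi^3\gamma\sqrt{\mathcal D}+|v|(\mathcal D+\Lambda^2)\Big).$$
We absorb the term at time $t_1$ by means of (15) and Young's inequality. This yields
$$\sup_t\int\chi^4|\nabla v|^2+\int_{Q_1}\chi^4a|\partial_tu|^2\lesssim W+\sqrt{WX}+\|v\|_*\sqrt X+\Xi.\tag{17}$$

*Step 4: the second derivatives.* Apply (11) with $\chi^2$ in place of $\chi$. If $p\le2$, use $I_1$ and $a\ge1$. If $p\ge2$, use $I_2$ and $a\le1$. In either case the time integral of the chosen term is at most $C(\sqrt{WX}+W)$. Thus $X$ is also bounded by the right-hand side of (17). Young's inequality and (16) now give the result. ∎

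*Proof of Lemma 4.* The constants $\theta$ and $C_1$ will be determined by (L3) and Lemma 5. Suppose that the conclusion fails for a sequence $(u_k,\ell_k)$ with $0<Y_k:=Y(u_k,\ell_k)\to0$. We omit the index $k$ where possible.

Since $v_k$ is uniformly Lipschitz in $x$ and $\|v_k\|_*\to0$, we have $\|v_k\|_{L^\infty(Q_1)}\to0$. By Lemma 5, the maps $\hat v_k:=v_k/\sqrt{Y_k}$ are bounded in $L^\infty_tH^1_x(Q_{1/2})$. Therefore the products
$$v\otimes J,\qquad(\nabla v)J,\qquad vG,\qquad\nabla\rho\otimes\nabla v,\qquad(\rho-\rho_0)\nabla v$$
are $O(Y_k)$ in $L^1(Q_{1/2})$. Moreover, $(\rho-\rho_0)v$ is $O(Y_k)$ in $L^\infty_tL^1_x(Q_{1/2})$.

By (9), for every $\varphi\in C_c^\infty(B_{1/2})$,
$$\Big|\int\varphi\,\big(\hat v_k(t)-\hat v_k(t')\big)\Big|\le C_\varphi\big(|t-t'|^{1/2}+Y_k^{1/2}\big).$$
By the theorems of Rellich and Arzelà-Ascoli, a subsequence converges in $L^\infty_tL^2_x(Q_{1/2})$ to a map $\hat v$. We may also assume that $\xi_k/\sqrt{w_{0,k}}\to\hat\xi$, where $|\hat\xi|\le1$.

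The same bounds, together with (9) and the identity $\rho\nabla^2v=\nabla(\rho\nabla v)-\nabla\rho\otimes\nabla v$, show that
$$\rho\,\partial_tv=\rho_0\,\partial_tv+O(Y_k),\qquad\rho\nabla^2v=\rho_0\nabla^2v+O(Y_k)$$
in the sense of distributions. The equation in (5) can be written as
$$\partial_tv=\Delta v+(p-2)w^{-1}\sum_i(\nabla u:\partial_i\nabla v)\,\partial_iu+O(\Lambda).$$
Multiply it by $\rho$, and replace $\nabla u/\sqrt w$ by $\xi/\sqrt{w_0}$. The error is $O(\gamma\sqrt{\mathcal D})$, which is $O(Y_k)$ in $L^1(Q_{1/2})$. Dividing by $\rho_0\sqrt{Y_k}$ and passing to the limit, we find
$$\partial_t\hat v-\operatorname{div}\big(\nabla\hat v+(p-2)(\hat\xi:\nabla\hat v)\hat\xi\big)=g,\qquad|g|\lesssim1.$$

Let $\hat\ell$ be given by (L3), and set $\ell_k':=\ell_k+\sqrt{Y_k}\,\hat\ell$. The first inequality of the lemma holds with a universal constant $C_1$. Furthermore,
$$\|(u_k-\ell_k')_{2\theta}\|_*^2\le\big(C\theta^{3/2}+o(1)\big)Y_k.$$
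We apply Lemma 5 to $(u_k)_{2\theta}$ and $(\ell'_k)_{2\theta}$. For fixed $\theta$, the last term in $\Xi$ is $o(Y_k)$. Hence
$$Y\big((u_k)_\theta,(\ell'_k)_\theta\big)\le\big(C\theta^{3/2}+o(1)\big)Y_k.$$
This is a contradiction if $C\theta^{1/2}<1$. ∎

### 3.5 Uniform $C^{1,\alpha}$ estimates and the proof of Proposition 1

**Lemma 6.** *There exists $\kappa\in(0,1/2)$ such that every $\kappa$-admissible map satisfies at least one of the following:*

*(a) $w\le1-\kappa$ a.e. in $Q_{2\kappa}$;*

*(b) $\inf_\xi\,r^{-d-2}\int_{Q_r}|\nabla u-\xi|^2\lesssim r$ for every $0<r\le1$.*

*Proof.* Suppose first that there is an affine map $\ell$ such that $|w_0-1|\le1/4$ and $Y(u_{1/2},\ell_{1/2})$ is below a small universal constant. Then Lemma 4 can be iterated indefinitely. Indeed, the changes in $\nabla\ell$ are bounded by a geometric series with small sum, so $w_0$ stays in $[1/2,2]$. After $j$ steps we have $Y\le\theta^j$, and Lemma 5 gives (b).

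Now let $u_k$ be $\kappa_k$-admissible maps for which (a) fails, with $\kappa_k\to0$. It suffices to find such affine maps along a subsequence.

By Lemma 2, we can apply (L2) to $1-w_k^s$. Since (a) fails and $\sigma$ is arbitrary, $w_k\to1$ in $L^1(Q_1)$.

For $0<\epsilon\le1$, the Caccioppoli inequality for the subsolution $(w_k^s-1+\epsilon)_+$ gives
$$\int_{Z\cap\{w_k^s>1-\epsilon\}}|\nabla w_k^s|^2\le C_Z(\epsilon^2+\kappa_k^2)$$
on every compact set $Z\subset Q_1$. The case $\epsilon=1$ bounds $\nabla w_k^s$ in $L^2(Z)$. Since the measure of $\{w_k^s\le1-\epsilon\}$ tends to zero for each $\epsilon$, it follows that $\nabla w_k^s\to0$ in $L^1_{\rm loc}(Q_1)$.

Testing (12) with a cut-off, we deduce that $w_k^{s-1}|\nabla^2u_k|^2\to0$ in $L^1_{\rm loc}(Q_1)$. By (7), $\mathcal D_k\to0$ in measure. As $\mathcal D_k$ is bounded in $L^1$, we get $\sqrt{\mathcal D_k}\to0$ in $L^1(Q_1)$, and hence $J_k\to0$ in $L^1(Q_1)$. Testing (8) with a cut-off, we then find that $a_k|\partial_tu_k|^2$ and $G_k$ tend to zero in $L^1_{\rm loc}(Q_1)$.

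After a translation in $\mathbb R^m$, we may assume that $u_k(0)=0$. By Lemma 3, a subsequence converges uniformly on $Q_1$. By (9) and (7), both $\partial_t(\rho_ku_k)$ and $\nabla(\rho_k\nabla u_k)$ tend to zero in distributions. Since $\rho_k\to1$, the limit of $u_k$ is an affine map $\ell$.

For $\zeta\in C_c^\infty(Q_1)$, an integration by parts gives
$$\int\zeta\,(\rho_k\nabla u_k-\nabla\ell):\nabla(u_k-\ell)\to0.$$
Thus $\nabla u_k\to\nabla\ell$ in measure, and so $|\nabla\ell|^2+h_k(0)\to1$. Finally, Lemma 5 and the uniform convergence imply that $Y((u_k)_{1/2},\ell_{1/2})\to0$. ∎

*Proof of Proposition 1.* The first estimate is Lemma 3. For the second, fix a point of $Q_{3/2}$ and rescale around it with $r=\kappa/4$ and $\lambda=1$. The resulting map, still denoted by $u$, is $\kappa$-admissible. Define $\alpha\in(0,1/2)$ by $\kappa^{2\alpha}=1-\kappa$.

As long as alternative (a) holds, we rescale by (6) with $r=\kappa$ and $\lambda=\kappa^\alpha$. Since $\inf h>0$, this process stops after some number $j\ge0$ of steps, and then (b) holds. For $\kappa^j\le r\le1$, we have $|\nabla u|\lesssim r^\alpha$ in $Q_r$. For $r<\kappa^j$, alternative (b) gives
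$$\inf_\xi\,r^{-d-2}\int_{Q_r}|\nabla u-\xi|^2\lesssim\kappa^{2\alpha j}\,\frac r{\kappa^j}\le r^{2\alpha}.$$
The constants do not depend on $j$ or on the point. Campanato's characterization of Hölder continuity concludes the proof. ∎

## 4. Asymptotic analysis of the penalized flow

### 4.1 Global smooth solutions

Fix a smooth function $F\ge0$ on $\mathbb R^m$ which equals $\operatorname{dist}^2(\cdot,N)$ near $N$, is positive outside $N$, and is constant outside a compact set. For $\delta>0$ and $K\ge0$, let $h:=\delta^2+K^2F$ and $w:=|\nabla u|^2+h(u)$. The penalized flow of [11] is
$$\partial_tu=\Delta u+q\frac{(\nabla u)\nabla w}{w}-\tfrac12Dh(u).\tag{18}$$

The next result establishes the hypothesis made in [11]. The case $K=0$ is the flow into Euclidean space.

**Proposition 2.** *For every $\delta>0$, $K\ge0$ and every datum in $C_b^\infty(\mathbb R^d;\mathbb R^m)$, the system (18) has a unique solution which belongs to $C_b^\infty(\mathbb R^d\times[0,T])$ for all $T$.*

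We first record a version of Lemma 2 that is uniform in $K$.

**Lemma 7.** *Smooth solutions of (18) satisfy*
$$\partial_tw^s-\operatorname{div}(\mathcal A\nabla w^s)+w^{s-1}\big(|\nabla^2u|^2+|Dh(u)|^2\big)\le C\min\{w,K^2\}\,w^s,\tag{19}$$
*with $C$ independent of $\delta$ and $K$.*

*Proof.* Identity (13) does not use the bounds in Definition 1. With $f=-\frac12Dh$, it becomes
$$\partial_tw-\operatorname{div}(\mathcal A\nabla w)=-2|\nabla^2u|^2-\tfrac12|Dh|^2-2\sum_iD^2h(\partial_iu,\partial_iu)+q\,(Dh-2\Delta u)\cdot\frac{(\nabla u)\nabla w}{w}.$$
The last term is at most $|\nabla^2u|^2+\frac18|Dh|^2+C|\nabla w|^2/w$, where $C$ depends only on $d$ and $p$.

The term containing $D^2h$ is always at most $CK^2w$. We claim that it is also at most $\frac18|Dh|^2+Cw^2$. Near $N$, we have $D^2F\ge-C\sqrt F$ and $|Dh|=2K^2\sqrt F$, so the term is at most $C|Dh|w$. Away from $N$, we have $K^2\lesssim w$. This proves the claim.

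We now multiply by $sw^{s-1}$ and absorb $|\nabla w|^2/w$, as in Lemma 2. ∎

*Proof of Proposition 2.* By (L4), there is a maximal solution on some interval $[0,T)$. Suppose that $T<\infty$. By (19) and the maximum principle,
$$\sup w^s(t)\le e^{CK^2t}\sup w^s(0),$$
so $w\le\lambda^2$ on $[0,T)$ for some $\lambda$. Since $h\ge\delta^2$ and $Dh$ is bounded, there is $r>0$ such that the rescaling (6) around any point of $\mathbb R^d\times[T/2,T)$ is $1$-admissible. By Proposition 1, the Hölder norms of $u$ and $\nabla u$ are bounded up to time $T$. By (L4) the solution can be continued, a contradiction. ∎

Along (18), the balance law (8) holds with $G=-pa|\partial_tu|^2$. For periodic solutions it gives the energy identity. In general, testing it with $e^{-|x-x_0|}$ and applying Gronwall's lemma, we obtain
$$\sup_{x_0}\Big(\sup_{t\le T}\int_{B_1(x_0)}\rho(t)+\int_0^T\!\!\int_{B_1(x_0)}a|\partial_tu|^2\Big)\le C_T\sup_{x_0}\int_{B_1(x_0)}\rho(0).\tag{20}$$
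A direct computation also gives the stress-energy identity
$$\nabla\rho=p\operatorname{div}\big(a(\nabla u)^T\nabla u\big)-pa(\nabla u)^T\partial_tu.\tag{21}$$

### 4.2 An $L^\infty$–$L^1$ estimate

Let $P_r(z_0):=B_r(x_0)\times(t_0-r^2,t_0+r^2)$. For a measure $\mu$ on $\mathbb R^d\times(0,\infty)$ and $2R^2<t_0$, define
$$\Psi_\mu(z_0,R):=R^{p-d-2}\int_{\{t_0-2R^2<t<t_0-R^2\}}e^{-|y-x_0|^2/(20R^2)}\,d\mu(y,t).$$

**Proposition 3.** *There exists $\varepsilon_0>0$, independent of $\delta$ and $K$, with the following property. Let $u$ be a solution given by Proposition 2, and let $\mu=\rho\,dx\,dt$. If $\Psi:=\Psi_\mu(z_0,R)\le\varepsilon_0$, then*
$$R^2\sup_{P_{R/8}(z_0)}w\lesssim\Psi^{1/s}.$$

We use the monotonicity formula of [11], which in the scalar case is due to Banerjee & Garofalo [2]. Let $\Gamma(x,\tau)$ denote the heat kernel.

**Lemma 8.** *The quantity $\tau^{p/2}\int\rho(y,t_1-\tau)\,\Gamma(y-x_1,\tau)\,dy$ is non-decreasing in $\tau\in(0,t_1]$.*

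*Proof.* Let $\tau=t_1-t$. We use (8), the equation $\partial_t\Gamma=-\Delta\Gamma$, identity (21) tested with $\nabla\Gamma$, and the formula $\nabla^2\Gamma=\nabla\Gamma\otimes\nabla\Gamma/\Gamma-\Gamma\,\mathrm{Id}/(2\tau)$. Together they give
$$\frac d{dt}\int\rho\Gamma=-p\int a\Big|\partial_tu+\frac{(\nabla u)\nabla\Gamma}\Gamma\Big|^2\Gamma+\frac p{2\tau}\int a|\nabla u|^2\Gamma\le\frac p{2\tau}\int\rho\Gamma.\qquad∎$$

*Proof of Proposition 3.* Let $z=(x,t)\in P_{R/2}(z_0)$ and $r\le R/2$. We apply Lemma 8 with centre $(x,t+r^2)$. The times in $Q_r(z)$ correspond to $r^2<\tau<2r^2$. The times in the definition of $\Psi$ correspond to $3R^2/4<\tau<5R^2/2$, and in this range
$$\Gamma(y-x,\tau)\lesssim R^{-d}e^{-|y-x_0|^2/(20R^2)}.$$
Therefore
$$r^{p-d-2}\int_{Q_r(z)}\rho\lesssim\Psi.\tag{22}$$

We now select a point of almost maximal energy density, as in [3, 5]. Choose $\sigma\in[0,R/2)$ maximizing $(R/2-\sigma)^2\max_{\overline{P}_\sigma(z_0)}w$, where $\overline P_0(z_0):=\{z_0\}$. Let the inner maximum be attained at $z_1$. Put $L^2:=w(z_1)$ and $r_1:=(R/2-\sigma)/2$. Then $w\le4L^2$ in $Q_{r_1}(z_1)$.

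If $Lr_1\ge1$, then (19), (L1) and (22) on $Q_{1/L}(z_1)$ give
$$L^{2s}\lesssim L^{d+2}\int_{Q_{1/L}(z_1)}w^s\lesssim L^{2s-p+d+2}\int_{Q_{1/L}(z_1)}\rho\lesssim L^{2s}\Psi.$$
This is impossible if $\varepsilon_0$ is small. Hence $Lr_1<1$, and so $w\le64R^{-2}$ in $P_{R/4}(z_0)$. The same computation on $Q_{R/8}(z)$, for $z\in P_{R/8}(z_0)$, now gives $w^s(z)\lesssim R^{-2s}\Psi$. ∎

### 4.3 The singular set

Consider a sequence of solutions of (18), with arbitrary parameters $\delta_k>0$ and $K_k\geq0$, for which the right-hand side of (20) is bounded. Suppose that $\rho_k\,dx\,dt\rightharpoonup\mu$. By (20), we have $\mu=\mu_t\,dt$, where $\mu_t(B_1(x))$ is bounded uniformly in $x$ and in $t\le T$. Consequently, the quantities $\Psi$ converge along the sequence, and $\Psi_\mu(\cdot,R)$ is continuous. The set
$$\Sigma[\mu]:=\big\{z=(x,t):\ \Psi_\mu(z,R)\ge\varepsilon_0\text{ whenever }0<2R^2<t\big\}$$
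is therefore relatively closed in $\mathbb R^d\times(0,\infty)$.

**Lemma 9.** *The set $\Sigma=\Sigma[\mu]$ has the properties stated in Theorem 1(ii).*

The assertion about non-integer $p$ is a parabolic counterpart of the absence of defect measures for stationary maps, proved by Naber, Valtorta & Veronelli [16] for homogeneous targets.

*Proof.* Let $Z\subset\Sigma$ be compact. For small $R$, let $z_1,\dots,z_n$ be a maximal $R$-separated subset of $Z$. Then
$$n\,\varepsilon_0R^{d+2-p}\le\int\sum_i\mathbf 1_{(t_i-2R^2,\,t_i-R^2)}(t)\,e^{-|y-x_i|^2/(20R^2)}\,d\mu.$$
The integrand is bounded by a dimensional constant. It is also dominated by a fixed $\mu$-integrable function, and it tends to zero outside $Z$ as $R\to0$. Hence
$$\mathcal H^{d+2-p}_{\rm par}(Z)\lesssim\mu(Z)\qquad\text{if }p\le d.\tag{23}$$
If $Z$ lies in one time slice, the integral is at most $C_ZR^2$, so $n\le C_ZR^{p-d}$. This proves the bound on the slices. It also shows that $\Sigma$ is empty if $p>d$.

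Now let $p<d$ be a non-integer. By (23), it suffices to prove that $\mu(\Sigma)=0$. Along a subsequence,
$$p\,a_k(\nabla u_k)^T\nabla u_k\,dx\,dt\rightharpoonup S\mu,\qquad S\ge0,\quad\operatorname{tr}S\le p.$$
By (20) and the Cauchy-Schwarz inequality, we may also assume that
$$p\,a_k(\nabla u_k)^T\partial_tu_k\,dx\,dt\rightharpoonup H\mu,\qquad H\in L^2_{\rm loc}(\mu).$$
Thus (21) gives, for a.e. $t$ and every $X\in C^1_c(\mathbb R^d;\mathbb R^d)$,
$$\int(\operatorname{div}X-S:\nabla X)\,d\mu_t=\int H\cdot X\,d\mu_t.$$
With radial vector fields centred at $x$, this implies, in the sense of distributions in $r$,
$$r\frac d{dr}\mu_t(B_r(x))\ge(d-p)\,\mu_t(B_r(x))-r\int_{B_r(x)}|H|\,d\mu_t.$$

For $\mu_t$-a.e. $x$, the last integral is at most $C_x\mu_t(B_r(x))$ for small $r$. At such points, $e^{C_xr}r^{p-d}\mu_t(B_r(x))$ is non-decreasing for small $r$, so the $(d-p)$-density of $\mu_t$ exists and is finite. Since $\Sigma_t$ has locally finite $\mathcal H^{d-p}$ measure, this density is positive $\mu_t$-a.e. on $\Sigma_t$ [14, Theorem 6.9].

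Marstrand's theorem [14, Theorem 14.10] states that if a Radon measure has a positive and finite $\beta$-density on a set of positive measure, then $\beta$ is an integer. Hence $\mu_t(\Sigma_t)=0$ for a.e. $t$. ∎

### 4.4 Proof of Theorem 1

For $p=2$ the equation does not depend on $\delta$, so in that case we may assume $\delta>0$.

*Step 1: the limit $K\to\infty$, for $\delta>0$.* Let $u_{0,K}$ be the mollification of $u_0$ at scale $K^{-2}$. Then $K|u_{0,K}-u_0|\to0$ in $L^p$, uniformly on unit balls. Hence the initial energy densities converge in $L^1_{\rm loc}$ to $(\delta^2+|\nabla u_0|^2)^{p/2}$, with uniform local bounds. Let $u_K$ be the solution given by Proposition 2. It is periodic if $u_0$ is.

By (20), $\partial_tu_K$ is bounded in $L^{\min\{p,2\}}_{\rm loc}$, up to time $0$. For $p\ge2$ this follows from $a\ge\delta^{p-2}$. For $p<2$ it follows from
$$|\partial_tu|^p\lesssim a|\partial_tu|^2+\rho.\tag{24}$$
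Along a subsequence, $\rho_K\,dx\,dt\rightharpoonup\mu$ and $u_K\to u$ in $L^1_{\rm loc}(\mathbb R^d)$, locally uniformly in $t\ge0$. The map $u$ takes values in $N$, and $u(0)=u_0$. Set $\Sigma:=\Sigma[\mu]$. Then (ii) holds, by Lemma 9.

Suppose that $\Psi_\mu(z_0,R)<\varepsilon_0$. By Proposition 3, $w_K$ is bounded in $P:=P_{R/8}(z_0)$ for large $K$. By (19), the Caccioppoli inequality and $w_K\ge\delta^2$, the functions $\nabla^2u_K$ and $Dh(u_K)$ are bounded in $L^2_{\rm loc}(P)$. The same then holds for $\nabla w_K$ and $\partial_tu_K$. In particular, $\nabla u_K\to\nabla u$ in $L^2_{\rm loc}(P)$.

Moreover, $u_K$ is uniformly close to $N$ in $P$, so
$$K^2F(u_K)=\frac{|Dh(u_K)|^2}{4K^2}\to0\qquad\text{in }L^1_{\rm loc}(P).$$
Hence $w_K\to w=\delta^2+|\nabla u|^2$ in measure, and $\nabla w_K\rightharpoonup\nabla w$ in $L^2_{\rm loc}(P)$.

The vector $Dh(u_K)$ is normal to $N$ at the point nearest to $u_K$. Its weak limit is therefore normal to $N$ at $u$. Passing to the limit in (18), we obtain the tangential part of (2). The normal part holds because $u$ takes values in $N$.

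Since $|\mathrm{II}_u(\nabla u,\nabla u)|\lesssim w$, Theorem 2 applies, after rescaling, on cylinders of radius $cR$ compactly contained in $P$. Here $c>0$ does not depend on $\delta$. By (L4), $u$ is smooth in $P$. This proves (i). Since $\Sigma$ has zero Lebesgue measure, (iii) follows by lower semicontinuity.

*Step 2: the limit $\delta\to0$.* Let $u^\delta$ and $\mu^\delta$ be given by Step 1. Choose a sequence $\delta\to0$, with $\delta\le1$, along which $\mu^\delta\rightharpoonup\mu$. Set $\Sigma:=\Sigma[\mu]$. By a diagonal argument, $\mu$ is a limit of the kind considered in Section 4.3, so (ii) holds.

If $\Psi_\mu(z_0,R)<\varepsilon_0$, then $\Psi_{\mu^\delta}(z_0,R)<\varepsilon_0$ for small $\delta$. By Step 1, the Hölder norms of $u^\delta$ and $\nabla u^\delta$ near $z_0$ are bounded independently of $\delta$. Along a subsequence, $u^\delta\to u$ and $\nabla u^\delta\to\nabla u$ locally uniformly outside $\Sigma$. Where $\nabla u\ne0$, the convergence is smooth, by (L4). This proves (i), and (iii) follows from Fatou's lemma. Every slice $\Sigma_t$ is Lebesgue null, so $u$ is continuous in $L^1_{\rm loc}$ at every positive time.

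It remains to consider $t=0$. For a.e. $x$,
$$\mathcal M(x):=\sup_{r>0}\,r^{-d}\int_{B_r(x)}(1+|\nabla u_0|^2)^{p/2}<\infty.$$
Apply Lemma 8 down to the initial time and let $K\to\infty$. This gives
$$\Psi_{\mu^\delta}\big((x,t),\sqrt t/2\big)\lesssim t^{p/2}\mathcal M(x).$$
If $t$ is small, depending only on $\mathcal M(x)$, then Proposition 3 and Theorem 2 yield
$$|u^\delta(x,t)-u^\delta(x,t')|\lesssim\big(t^{p/2}\mathcal M(x)\big)^{1/(2s)}\qquad\text{for }(1-c)t\le t'\le t.$$
We sum over a geometric sequence of times and use $u^\delta(0)=u_0$. For a.e. $x$, this gives the same bound for $|u^\delta(x,t)-u_0(x)|$. The bound is uniform in $\delta$, so $u(t)\to u_0$ almost everywhere, and hence in $L^1_{\rm loc}$.

*Step 3: the equation at critical points, for $\delta=0$.* Let $Z$ be a compact set disjoint from $\Sigma$.

If $p>2$, then $a^\delta\partial_tu^\delta=\sqrt{a^\delta}\,(\sqrt{a^\delta}\,\partial_tu^\delta)$ is bounded in $L^2(Z)$. It converges pointwise to $a\partial_tu$ where $\nabla u\ne0$. It converges to zero in $L^2(Z\cap\{\nabla u=0\})$, since $a^\delta\to0$ uniformly on that set. Hence (1) holds in the sense of distributions outside $\Sigma$.

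If $p<2$, then (20) and (24) give $\partial_tu\in L^p_{\rm loc}$. On $Z$ the weights $a^\delta$ are bounded below, so Lemma 1 bounds $\nabla^2u^\delta$ in $L^2(Z)$. On $Z\cap\{\nabla u=0\}$ we have $a^\delta\to\infty$ uniformly, so (20) forces $\partial_tu=0$ a.e. on that set. Since also $\nabla^2u=0$ a.e. there, (v) follows.

*Step 4: the equation across $\Sigma$.* Let $\delta>0$ or $p\ge2$. Then $a\in L^1_{\rm loc}$. By (3), both $a\partial_tu$ and $a\,\mathrm{II}_u(\nabla u,\nabla u)$ belong to $L^1_{\rm loc}$, and $a\nabla u\in L^{p/(p-1)}_{\rm loc}$. Since $\Sigma$ is closed, (1) holds on $\mathbb R^d\setminus\Sigma_t$ for a.e. $t$. If $p>d$, there is nothing more to prove.

Let $p\le d$, and fix such a time $t$ and $\varphi\in C_c^\infty(\mathbb R^d;\mathbb R^m)$. The compact set $\Sigma_t\cap\operatorname{spt}\varphi$ has finite $\mathcal H^{d-p}$ measure, and therefore zero $p$-capacity. For $p<d$ this is proved in [8, §4.7], and for $p=d$ the set is finite. There are thus cut-offs $0\le\eta_j\le1$, equal to $1$ near this set, such that $\eta_j\to0$ in $W^{1,p}$ and almost everywhere.

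Testing with $(1-\eta_j)\varphi$ and letting $j\to\infty$, we obtain (1) on the whole time slice. Integrating in $t$ proves (iv). ∎
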